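\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prp}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\lie}{\mathfrak}
\newcommand{\mA}{\mathsf{A}}
\newcommand{\mB}{\mathsf{B}}
\newcommand{\mC}{\mathsf{C}}
\newcommand{\mM}{\mathsf{M}}
\newcommand{\pr}{\mathsf{p}}

\begin{document}
\title[Asymptotic sharpness of the homogeneous dimension]{Asymptotic sharpness of the homogeneous dimension in spectral multiplier theorems}
\author{Claude}
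\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the smoothness required in Mihlin--H\"ormander theorems for sublaplacians, and for commuting systems of homogeneous operators, on stratified Lie groups. Half the homogeneous dimension $Q$ is always enough, and on many groups half the topological dimension $d$ is enough. For every $k \geq 2$ and every large $d$, we construct a group of step $k$ and dimension $d$ on which every such system requires $kd/2 - O(d^{2/3})$ derivatives. Since $Q \leq kd$, the order $Q/2$ is asymptotically optimal in every step. We also show that the best bound in terms of $d$ alone is quadratic.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a stratified Lie group of step $k$, with Lie algebra $\lie{g} = \lie{g}_1 \oplus \dots \oplus \lie{g}_k$. Its topological dimension $d = \sum_j \dim \lie{g}_j$ and its homogeneous dimension $Q = \sum_j j \dim \lie{g}_j$ satisfy $d \leq Q \leq kd$. Let $L = (L_1,\dots,L_\ell)$ be a \emph{homogeneous weighted subcoercive system} on $G$, in the sense of \cite{M1,M2}. This means that the $L_j$ are commuting, formally self-adjoint, left-invariant differential operators, homogeneous of degrees $\nu_j > 0$, which annihilate no common nonzero smooth vector in any nontrivial irreducible unitary representation. A homogeneous sublaplacian, alone or together with the central derivatives, is the basic example.

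Such a system has a joint functional calculus $m \mapsto m(L)$ on $L^2(G)$. Put $\epsilon_t(\lambda) = (t^{\nu_1}\lambda_1,\dots,t^{\nu_\ell}\lambda_\ell)$, and fix a smooth nonnegative cut-off $\beta$ which is compactly supported in $\R^\ell \setminus \{0\}$ and is not identically zero on any orbit of $\epsilon_t$ there. The \emph{Mihlin--H\"ormander threshold} $\varsigma(L)$ is the infimum of the $s > 0$ such that
\begin{equation}\label{eq:MH}
\|m(L)\|_{p \to p} \leq C_p \sup_{t > 0} \|(m \circ \epsilon_t)\,\beta\|_{B^s_{\infty,\infty}}
\end{equation}
for all $m$ and all $1 < p < \infty$. For a single $p \in [1,\infty]$, we denote by $\varsigma_p(L)$ the infimum of the $s > 0$ such that
\[\|m(L)\|_{p \to p} \leq C_K \|m\|_{B^s_{\infty,\infty}}\]
for all compact $K \subseteq \R^\ell \setminus \{0\}$ and all smooth $m$ supported in $K$. Clearly $\varsigma_p(L) \leq \varsigma(L)$ for $1<p<\infty$. Lower bounds for these quantities also apply when smoothness is measured in $L^q$ with $q < \infty$.

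For sublaplacians, Christ \cite{Ch} and Mauceri and Meda \cite{MaMe} proved that $\varsigma(L) \leq Q/2$. Martini \cite[Theorems 2.7 and 4.6]{M2} extended this to all the above systems, and by interpolation one has
\begin{equation}\label{eq:upper}
\varsigma(L) \leq \frac{Q}{2}, \qquad \varsigma_p(L) \leq Q \left|\frac1p - \frac12\right|.
\end{equation}
M\"uller and Stein \cite{MS} and Hebisch \cite{He} discovered that the threshold of a sublaplacian on a Heisenberg group is only $d/2$. The order $d/2$ was later shown to suffice for all systems on products of M\'etivier and Euclidean groups \cite{M2}, for sublaplacians on further two-step groups \cite{M3,MM1}, and on the Engel group \cite{HY}. For sublaplacians, moreover, $\varsigma(L) < Q/2$ in step two \cite{MM2} and $\varsigma(L) \geq d/2$ in every step \cite{MM2,MMN}. These results raised the question of whether the threshold is always governed by the topological dimension; see \cite{M3,MM2,HY}.

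In this paper we determine, to leading order, how large the threshold can be in each step. We prove (Theorem~\ref{thm:main}) that, for every $k \geq 2$ and every sufficiently large $d$, there is a stratified group of step $k$ and dimension $d$ on which \emph{every} homogeneous weighted subcoercive system satisfies
\begin{equation}\label{eq:intro}
\varsigma(L) \geq \frac{kd}{2} - C_k d^{2/3}, \qquad \varsigma_p(L) \geq kd \left|\frac1p - \frac12\right| - C_k d^{2/3} \quad (1 \leq p \leq \infty).
\end{equation}
By \eqref{eq:upper}, the supremum of $\varsigma(L)/d$ over all sublaplacians on groups of step $k$ is therefore exactly $k/2$. The part $(Q-d)/2$ of the order $Q/2$, which can be removed entirely on the Heisenberg groups, cannot in general be reduced by any fixed proportion. This is so in every step, and a better choice of the operator does not help.

A second family of examples (Theorem~\ref{thm:quadratic}) has dimension $d = 2k$ and
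\[\varsigma(L) \geq \lfloor (k-1)^2/4 \rfloor.\]
Hence the largest threshold among groups of dimension $d$ is of order $d^2$. In \S\ref{section:applications} we deduce analogues of \eqref{eq:intro} for the wave equation, imaginary powers and Bochner--Riesz means, and for non-homogeneous sublaplacians. We do not compute the exact thresholds of our groups, and we do not know whether the exponent $2/3$ in \eqref{eq:intro} is optimal.

The proof rests on a simple duality. If an operator with convolution kernel $K$ maps a unit vector $\psi_0$ close to a unit vector $\psi_1$ in a unitary representation $\Pi$, then
\[\|K\|_1 \gtrsim \Big( \sup_{g \in G} |\langle \Pi(g) \psi_1,\psi_0\rangle| \Big)^{-1}.\]
Our groups are extensions of a much smaller group $S$. They have a family of representations $\pi_y$, where $y$ ranges over a space of dimension close to $d$, and a point $x \in S$ acts in $\pi_y$ with a phase that is quadratic in $y$ and homogeneous of degree $k$ in $x$. This phase is nondegenerate when $x$ is the endpoint of a sufficiently twisted horizontal curve (\S\ref{section:groups}). We show that the lowest eigenvalue of any positive Rockland operator, used as a Hamiltonian on $S$, has such curves among its trajectories (\S\ref{section:eigenvalue}), and we construct a wave packet that follows one of them for a long time $t$ (\S\ref{section:packets}). Stationary phase in $y$ then gives a factor $t^{-k/2}$ for almost every one of the $d$ dimensions.

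Geometric optics was used to bound multiplier thresholds from below by Martini, M\"uller and Nicolussi Golo \cite{MMN}. Their phases are scalar, and they lead to the value $d/2$. Our wave packets take values in an infinite-dimensional representation, and are built by the classical method of Lax \cite{La}, in the form familiar from adiabatic theory \cite{Te}. The decay of matrix coefficients that we exploit is of the kind studied in \cite{HM}.

\subsection*{Notation and preliminary remarks}
We write $\delta_t$ for the dilations of a stratified group, and $\D$, $\Sz$ for the spaces of test functions and Schwartz functions. For $g \in G$, we let $\langle g \rangle$ be one plus the distance from $g$ to the identity in a left-invariant Riemannian metric. The set $\{\langle g \rangle \leq R\}$ has measure $O(R^Q)$. Constants may depend on the group and on the operator, except for $C_k$, which depends only on $k$.

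A \emph{positive Rockland operator} is a nonnegative operator $P$ which by itself forms a homogeneous weighted subcoercive system. Let $\nu$ be its degree, and let $\Kern_P F$ be the convolution kernel of $F(P)$. We use the following known facts.
\begin{itemize}
\item[(R1)] In every unitary representation $\Pi$, the operator $d\Pi(P)$ is essentially self-adjoint on the smooth vectors, and for $F \in \D(\R)$
\[F(d\Pi(P)) = \int_G \Kern_P F(g) \, \Pi(g^{-1}) \,dg\]
(\cite[\S3, in particular Proposition 3.7]{M1}).
\item[(R2)] If $D$ is a product of at most $j\nu$ elements of $\lie{g}_1$, then
\[\|d\pi(D) f\| \leq C_{D,j} \big(\|f\| + \|d\pi(P)^j f\|\big)\]
for all irreducible unitary representations $\pi$ and all smooth vectors $f$ (\cite{HN}; see also \cite{tER}).
\item[(R3)] If $\pi$ is irreducible and nontrivial, then $d\pi(P)$ has compact resolvent and strictly positive eigenvalues \cite{tER}.
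\item[(R4)] If $\alpha \geq 0$ and $s > \alpha + Q/2$, then $\|\langle \cdot \rangle^\alpha \Kern_P F\|_1 \leq C \|F\|_{B^s_{\infty,\infty}}$ for all $F$ supported in a fixed compact set \cite[Theorem 2.7]{M2}.
\end{itemize}

\section{The groups and their representations}\label{section:groups}

Fix integers $k \geq 2$, $n \geq 0$, $N \geq 1$ and $N_0 \geq 0$. We always assume that one of the following two cases holds, and define $\kappa$ accordingly:
\begin{equation}\label{eq:kappa}
\kappa = \begin{cases}
kN(n-k+1) &\text{if $n \geq k$,}\\
\lfloor (k-1)^2/4 \rfloor &\text{if $n = 0$ and $N = 1$.}
\end{cases}
\end{equation}

Let $\lie{s}$ be the quotient of the free Lie algebra on $X_0,\dots,X_n$ by the span of those iterated brackets which have length greater than $k$, or in which the letters $X_1,\dots,X_n$ occur at least three times in total. This algebra is stratified, and the $[X_a,X_b]$ with $a<b$ form a basis of its second layer. Counting words gives
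\begin{equation}\label{eq:dimS}
\dim \lie{s} \leq C_k (n+1)^2.
\end{equation}

Let $\lie{a}$ be the graded Lie algebra with basis
\[A_j, B_j \ \text{ of degree $j$} \quad (1 \leq j \leq k-1), \qquad Z, U_a, V_a \ \text{ of degree $k$} \quad (1 \leq a \leq n),\]
whose nonzero brackets are $[A_j,B_{k-j}] = Z$. Let the generators of $\lie{s}$ act on $\lie{a}$ by
\begin{equation}\label{eq:action}
\begin{aligned}
[X_0,A_j] &= -A_{j+1}, & [X_0,B_j] &= B_{j+1} && (1 \leq j \leq k-2),\\
[X_a,A_{k-1}] &= -V_a, & [X_a,B_{k-1}] &= U_a && (1 \leq a \leq n),
\end{aligned}
\end{equation}
and by zero on the remaining basis elements. These maps are derivations which raise the degree by one. Any product of them in which $X_1,\dots,X_n$ occur at least twice is zero, so they define an action of $\lie{s}$. We set
\[\lie{g} = (\lie{s} \ltimes \lie{a}^N) \oplus \R^{N_0},\]
where $\lie{s}$ acts in the same way on the $N$ copies of $\lie{a}$, and $\R^{N_0}$ is central of degree one. By \eqref{eq:action}, $\lie{g}$ is stratified of step $k$, and
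\begin{equation}\label{eq:dimG}
d = \dim \lie{s} + N(2n+2k-1) + N_0.
\end{equation}
Let $G$ and $S$ be the corresponding simply connected groups. We denote by $\varpi : G \to S$ the projection, and by $\theta : S \to \R$ the homomorphism with $d\theta(X_0) = 1$ and $d\theta(X_a) = 0$ for $a \geq 1$.

Suppose first that $N = 1$. For $y = (\eta,\zeta) \in \R^n \times \R^n$, consider the following operators on functions of $w \in \R^{k-1}$:
\begin{gather*}
d\pi_y(A_j) = \partial_j, \qquad d\pi_y(B_j) = i w_{k-j}, \qquad d\pi_y(Z) = i,\\
d\pi_y(U_a) = i\eta_a, \qquad d\pi_y(V_a) = i\zeta_a, \qquad d\pi_y(\R^{N_0}) = 0,\\
d\pi_y(X_0) = \sum_{j=1}^{k-2} w_j \partial_{j+1}, \qquad d\pi_y(X_a) = \eta_a \partial_1 + i \zeta_a w_{k-1} \quad (1 \leq a \leq n).
\end{gather*}
They satisfy the relations of $\lie{a}$ and \eqref{eq:action}. They also satisfy the relations of $\lie{s}$. Indeed, $d\pi_y(\lie{a})$ is a Heisenberg algebra graded in degrees $1,\dots,k$; the $d\pi_y(X_a)$ with $a \geq 1$ belong to its part of degree one; and bracketing with $d\pi_y(X_0)$ raises the degree by one. We thus obtain a homomorphism from $G$ to the simply connected group of quadruples $(\mA,b,c,z)$, with $\mA$ unipotent lower triangular, which acts unitarily on $L^2(\R^{k-1})$ by
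\[f(w) \mapsto e^{i(c \cdot w + z)} f(\mA w + b).\]
We call the resulting representation $\pi_y$.

For general $N$, we take the tensor product of $N$ such representations, one for each copy of $\lie{a}$, with independent parameters. Thus $y = (\eta,\zeta) \in \R^{Nn} \times \R^{Nn}$, and $\pi_y$ acts on $L^2(\R^r)$, where $r = N(k-1)$. Since $d\pi_y(\lie{a}^N)$ generates the Weyl algebra, $\pi_y$ is irreducible and its space of smooth vectors is $\Sz(\R^r)$.

A \emph{horizontal curve with velocity} $v = (v_0,\dots,v_n)$ is a curve $\gamma$ in $S$ with $\gamma(0) = e$ and $\dot\gamma = \sum_a v_a X_a$, where the $X_a$ are regarded as left-invariant vector fields. Every point of $S$ lies on such a curve.

\begin{lem}\label{lem:formula}
There are continuous matrix-valued functions $\mA,\mB,\mM$ on $S$ such that, for all $g \in G$ and $x = \varpi(g)$,
\begin{equation}\label{eq:formula}
\pi_y(g) f(w) = e^{i \zeta \cdot \mM(x) \eta + i l_g(w,y)} \, f(\mA(x) w + \mB(x) \eta + b_g),
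\end{equation}
where $b_g \in \R^r$ and $l_g(w,\cdot)$ is a real affine function for each $w$. Each of $\mA,\mB,\mM$ consists of $N$ equal diagonal blocks. The blocks of $\mA(x)$ have entries $\theta(x)^{i-j}/(i-j)!$ for $i \geq j$, and zero for $i<j$. If $\gamma$ is a horizontal curve with velocity $v$, then the blocks of $\mM(\gamma(T))$ have entries
\begin{equation}\label{eq:M}
\int_0^T \int_0^\tau v_a(\tau) \, \frac{\big(\theta(\gamma(\tau)) - \theta(\gamma(\tau'))\big)^{k-2}}{(k-2)!} \, v_b(\tau') \,d\tau' \,d\tau \qquad (1 \leq a,b \leq n).
\end{equation}
In particular $\mM(\delta_t x) = t^k \mM(x)$.
\end{lem}
\begin{proof}
It is enough to consider $N=1$. Differentiating in $\tau$ shows that
\[\pi_y(\gamma(\tau)) f(w) = e^{i\Theta(\tau)} f(w(\tau)),\]
where $w(0) = w$, $\Theta(0) = 0$ and
\[\dot w_1 = \sum_{a \geq 1} \eta_a v_a, \qquad \dot w_{j+1} = v_0 w_j, \qquad \dot\Theta = w_{k-1} \sum_{a \geq 1} \zeta_a v_a.\]
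This triangular linear system gives $w(\tau) = \mA w + \mB\eta$ and $\Theta(\tau) = \zeta \cdot (\mM\eta + \mC w)$, with $\mA$ and $\mM$ as stated and some matrices $\mB$, $\mC$. These matrices are determined by the quadruples associated with $\gamma(\tau)$ as $y$ varies, so they depend only on the point $\gamma(\tau)$, and do so continuously. Finally, write $g = g'x$ with $g' \in \ker\varpi$. The operator $\pi_y(g')$ is a translation independent of $y$, followed by multiplication by $e^{il(w,y)}$ with $l$ real and affine. This gives \eqref{eq:formula}.
\end{proof}

Define the open set
\[S^\circ = \{x \in S : \theta(x) \neq 0, \ \det \mM(x) \neq 0\},\]
where the second condition is omitted if $n = 0$.

\begin{lem}\label{lem:twisted}
Let $\gamma$ be a horizontal curve with real-analytic velocity $v$. If $v_0(0) \neq 0$ and the functions $v_1,\dots,v_n$ are linearly independent, then $\gamma(T) \in S^\circ$ for all sufficiently small $T > 0$.
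\end{lem}
\begin{proof}
We have $\theta(\gamma(T)) = v_0(0) T + O(T^2)$. An invertible linear change of $v_1,\dots,v_n$ replaces the matrix \eqref{eq:M} by a congruent one. So we may assume that $v_a(\tau) = \tau^{r_a}(1+O(\tau))$ for $a \geq 1$, with $r_1 < \dots < r_n$. Then \eqref{eq:M} equals
\[T^{r_a+r_b+k} \left( v_0(0)^{k-2} \, \frac{r_b!}{(r_b+k-1)!} \, \frac{1}{r_a+r_b+k} + O(T) \right).\]
The Cauchy matrix with entries $1/(r_a+r_b+k)$ is invertible, and the claim follows.
\end{proof}

We need the following elementary form of stationary phase.

\begin{lem}\label{lem:phase}
Let $\Phi$ be a real quadratic polynomial on $\R^{2\rho}$ whose Hessian has all its singular values in $[\lambda/C_0,C_0\lambda]$. Let $u \in \D(\R^{2\rho})$ satisfy $|\partial^\alpha u| \leq \lambda^{|\alpha|/2}$ for $|\alpha| \leq 2\rho+1$. Then $|\int e^{i\Phi} u| \leq C \lambda^{-\rho}$, where $C$ depends only on $\rho$ and $C_0$.
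\end{lem}
\begin{proof}
By translating and rescaling, we may assume that $\lambda = 1$ and $\nabla\Phi(0) = 0$. The operator $(1+|\nabla\Phi|^2)^{-1}(1 - i\nabla\Phi \cdot \nabla)$ fixes $e^{i\Phi}$. Its coefficients and all their derivatives are $O((1+|z|)^{-1})$. After $2\rho+1$ integrations by parts, the integrand is $O((1+|z|)^{-2\rho-1})$.
\end{proof}

Here is the decay estimate for matrix coefficients.

\begin{prp}\label{prp:decay}
Let $\Omega \subseteq S^\circ$ be compact and let $t \geq 1$. Let $u_0,u_1$ be smooth functions of $(y,w)$, supported where $|y| \leq R$, such that
\begin{equation}\label{eq:symbol}
|\partial_y^\alpha u_j(y,w)| \leq C_{\alpha} \, t^{|\alpha|} (1+|w|)^{-r-1} \qquad\text{for all $\alpha$.}
\end{equation}
Then, for all $g \in G$ with $\varpi(g) \in \delta_t(\Omega)$,
\[\left| \int \langle \pi_y(g) u_1(y,\cdot), u_0(y,\cdot) \rangle \,dy \right| \leq C t^{-\kappa},\]
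where $C$ depends only on $\Omega$, $R$ and the $C_\alpha$. If $n=0$, the variable $y$ and the integral are absent.
\end{prp}
\begin{proof}
Let $\mA,\mB,\mM$ be evaluated at $\varpi(g)$. By \eqref{eq:formula}, we have to estimate
\begin{equation}\label{eq:overlap}
\iint e^{i\zeta \cdot \mM\eta + i l_g(w,y)} \, u_1(y,\mA w + \mB\eta + b_g) \, \overline{u_0(y,w)} \,dy\,dw.
\end{equation}

Suppose that $n \geq k$, and put $\rho = N(n-k+1)$. By homogeneity and compactness, all the singular values of $\mM$ are comparable to $t^k$. Since $\mB$ maps $\R^{Nn}$ to $\R^{N(k-1)}$, its kernel contains a subspace $W$ of dimension $\rho$. Decompose orthogonally
\[\eta = \eta' + \eta'', \quad \eta'' \in W, \qquad \zeta = \zeta' + \zeta'', \quad \zeta'' \in \mM W,\]
and fix $w,\eta',\zeta'$. As a function of $(\eta'',\zeta'')$, the phase in \eqref{eq:overlap} is $\zeta'' \cdot \mM\eta''$ plus an affine function. So all the singular values of its Hessian are comparable to $t^k$. The second argument of $u_1$ does not depend on $(\eta'',\zeta'')$. Hence the derivatives of order $|\alpha|$ of the amplitude are bounded by a multiple of
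\[t^{|\alpha|} (1+|w|)^{-r-1} \leq t^{k|\alpha|/2} (1+|w|)^{-r-1};\]
here we use that $k \geq 2$. By Lemma~\ref{lem:phase}, the integral in $(\eta'',\zeta'')$ is $O(t^{-k\rho}(1+|w|)^{-r-1})$. It remains to integrate over $w$ and over a bounded set of $(\eta',\zeta')$, and to recall that $k\rho = \kappa$.

Suppose now that $n = 0$ and $N = 1$, so that $r = k-1$, and put $\rho = \lfloor r/2 \rfloor$. Let $\tilde w \in \R^r$ consist of the last $\rho$ coordinates of $\mA w + b_g$ and the last $r-\rho$ coordinates of $w$. The integrand in \eqref{eq:overlap} is $O((1+|\tilde w|)^{-r-1})$. Up to sign, the Jacobian of $w \mapsto \tilde w$ is the lower left $\rho \times \rho$ minor of $\mA$, namely
\[\theta(\varpi(g))^{\rho(r-\rho)} \, \det\left( \frac{1}{(r-\rho+i-j)!} \right)_{1 \leq i,j \leq \rho}.\]
The last determinant is nonzero. Indeed, after the $i$-th row is multiplied by $(r-\rho+i-1)!$, the $(i,j)$ entry is a monic polynomial in $i$ of degree $j-1$, which gives a Vandermonde determinant. Since $|\theta(\varpi(g))|$ is comparable to $t$ and $\rho(r-\rho) = \kappa$, the estimate follows by changing variables.
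\end{proof}

\section{The lowest eigenvalue}\label{section:eigenvalue}

Let $P$ be any positive Rockland operator on the group $G$ of \S\ref{section:groups}, and let $\nu$ be its degree. For $\xi = (\xi_0,\dots,\xi_n) \in \R^{n+1}$, let $\pi_{\xi,y}$ be the product of $\pi_y$ with the character of $G$ that factors through $S$ and has differential $i\xi_a$ on $X_a$. Set
\[H(\xi,y) = d\pi_{\xi,y}(P).\]
By (R3), this operator has a lowest eigenvalue $E(\xi,y) > 0$.

\begin{lem}\label{lem:band}
The function $E$ is continuous, and $E(\xi,y) \to \infty$ as $|\xi| \to \infty$ for each $y$. There is an open set $\OO$, whose complement has measure zero, on which $E$ is real-analytic and has locally constant multiplicity. On $\OO$, the eigenprojection $\pr$ and the reduced resolvent $(H-E)^{-1}(1-\pr)$ map smooth $\Sz(\R^r)$-valued functions to smooth $\Sz(\R^r)$-valued functions.
\end{lem}
\begin{proof}
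The complex span of $1$ and $d\pi_{\xi,y}(\lie{g}_1)$ does not depend on $(\xi,y)$. Indeed, it is spanned by $1$, by $d\pi_0(X_0)$, and by the operators $\partial_1$, $w_{k-1}$ of each of the $N$ factors. Let $\HH^j$ be the completion of $\Sz(\R^r)$ in the norm defined by all products of at most $j$ of these operators. The intersection of the $\HH^j$ is $\Sz(\R^r)$, with its usual topology. By (R1) and (R2), the domain of $H(\xi,y)^j$ is $\HH^{j\nu}$.

Consequently, $H(\xi,y) - z : \HH^{(j+1)\nu} \to \HH^{j\nu}$ is an isomorphism whenever $z$ is not an eigenvalue. It depends polynomially on $(\xi,y,z)$, so its inverse is analytic in these variables, for every $j$. We can therefore use Riesz projections \cite[Chapter VII]{Ka}. Near any given point, the eigenvalues close to the lowest one are those of a real-analytic family of Hermitian matrices, and the rest of the spectrum stays above them. In particular $E$ is continuous. Outside the zero set of a nonzero analytic function, the number of distinct eigenvalues of this matrix family is maximal, and so their multiplicities are locally constant. Let $\OO$ be the set of points near which the multiplicity of $E$ is constant. Its complement is then a null set. On $\OO$, both $\pr$ and the reduced resolvent are contour integrals of the resolvent, which gives the stated regularity.

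Finally, fix $y$. The operator $d\pi_y(X_a)$ belongs to the Weyl algebra, so it equals $d\pi_y(D_a)$ for some $D_a$ in the enveloping algebra of $\lie{a}^N$. Hence $d\pi_{\xi,y}(X_a - D_a) = i\xi_a$. Applying (R2) to a lowest eigenvector gives $|\xi| \leq C(1+E(\xi,y))^j$, with $C$ and $j$ independent of $\xi$.
\end{proof}

The next proof uses the contact set argument of Aleksandrov; see \cite[\S9.1]{GT}.

\begin{lem}\label{lem:convex}
There is $(\xi^0,y^0) \in \OO$ at which $\partial_{\xi_0} E \neq 0$ and the Hessian $\partial_\xi^2 E$ is positive definite.
\end{lem}
\begin{proof}
By Fubini's theorem, we can choose $y^0$ so that $(\xi,y^0) \in \OO$ for almost all $\xi$. We drop $y^0$ from the notation. Choose $R$ such that $E(\xi) \geq E(0)+1$ for $|\xi| \geq R$. If $|v| \leq 1/(5R)$, then the minimum of $E(\xi) - v \cdot \xi$ over $|\xi| \leq 2R$ is attained only at points with $|\xi| < R$. Let $\Gamma$ be the set of all such minimum points, as $v$ varies.

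Let $\xi \in \Gamma$ correspond to $v$, and let $f$ be a unit lowest eigenvector of $H(\xi)$. The polynomial $\xi'' \mapsto \langle H(\xi'') f,f\rangle$ majorizes $E$ and agrees with it at $\xi$. So its gradient at $\xi$ is $v$; in particular, $v$ is a function of $\xi \in \Gamma$. By (R2), the coefficients of this polynomial are bounded uniformly in $\xi \in \Gamma$. Thus
\begin{equation}\label{eq:contact}
0 \leq E(\xi'') - E(\xi) - v \cdot (\xi''-\xi) \leq C|\xi''-\xi|^2 \qquad\text{for $|\xi''| \leq 2R$.}
\end{equation}
If $\xi' \in \Gamma$ corresponds to $v'$, then \eqref{eq:contact} for $\xi$ and for $\xi'$ gives
\[(v'-v) \cdot (\xi''-\xi') \leq C|\xi''-\xi|^2.\]
Take $\xi''-\xi'$ of length $|\xi-\xi'|/2$ in the direction of $v'-v$. We obtain $|v'-v| \leq 5C|\xi'-\xi|$.

So $\xi \mapsto v$ is a Lipschitz map from $\Gamma$ onto a ball, and it maps $\Gamma \setminus \OO$ to a null set. On $\Gamma \cap \OO$ it coincides with $\nabla E$, whose critical values on $\OO$ form a null set by Sard's theorem. Choose $v$ in the ball, outside these two null sets, with $v_0 \neq 0$. At a corresponding point $\xi^0 \in \Gamma$, the Hessian of $E$ is nonsingular, and it is nonnegative by \eqref{eq:contact}.
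\end{proof}

From now on, $(\xi^0,y^0)$ is the point given by Lemma~\ref{lem:convex}.

\begin{lem}\label{lem:trajectory}
There is a real skew-symmetric matrix $J$ of order $n+1$ with the following property. If
\begin{equation}\label{eq:euler}
\dot\xi = J \, \nabla_\xi E(\xi,y^0), \qquad \xi(0) = \xi^0,
\end{equation}
then the horizontal curve $\gamma$ with velocity $v(\tau) = \nabla_\xi E(\xi(\tau),y^0)$ satisfies $\gamma(T) \in S^\circ$ for all sufficiently small $T>0$.
\end{lem}
\begin{proof}
For any $J$, the function $v$ is analytic and $v_0(0) \neq 0$. By Lemma~\ref{lem:twisted}, it is enough to find $J$ for which the vectors $v(0),v'(0),\dots,v^{(n)}(0)$ are linearly independent. This is trivial if $n=0$.

Otherwise, note that an affine change of the variable $\xi$ preserves both this condition and the family of equations \eqref{eq:euler}. So we may assume that $\xi^0 = 0$, that the Hessian at $0$ is the identity, and that the gradient at $0$ is $c e_0$ with $c \neq 0$; here $e_0,\dots,e_n$ is the standard basis. Take
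\[J = J_1 + \varepsilon (e_1 e_0^T - e_0 e_1^T), \qquad J_1 = \sum_{a=1}^{n-1} (e_{a+1} e_a^T - e_a e_{a+1}^T).\]
For $\varepsilon = 0$ the solution of \eqref{eq:euler} is constant. By smooth dependence on $\varepsilon$,
\[v(\tau) = c e_0 + \varepsilon z(\tau) + O(\varepsilon^2), \qquad \dot z = J_1 z + c e_1, \quad z(0) = 0,\]
and this expansion can be differentiated in $\tau$. The vectors $z^{(j)}(0) = cJ_1^{j-1} e_1$, $1 \leq j \leq n$, form a basis of the span of $e_1,\dots,e_n$. Hence every sufficiently small $\varepsilon \neq 0$ will do.
\end{proof}

\section{Wave packets}\label{section:packets}

For $t \geq 1$, define a unitary representation $\Pi_t$ of $G$ on $L^2(S \times \R^{2Nn}; L^2(\R^r))$ by
\[(\Pi_t(g) \psi)(x,y) = \pi_y(g) \, \psi\big(x \, \delta_{1/t}(\varpi(g)), y\big).\]
Smooth, compactly supported, $\Sz(\R^r)$-valued functions of $(x,y)$ will be called \emph{amplitudes}. They are smooth vectors of $\Pi_t$.

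\begin{prp}\label{prp:packets}
There exist $T>0$, a function $\chi \in \D(\left]0,\infty\right[)$, compact sets $\Omega_0,\Omega_1 \subseteq S$ with $\Omega_0^{-1}\Omega_1 \subseteq S^\circ$, real smooth functions $\phi_0,\phi_1$ of $(x,y)$, and amplitudes $f_0,f_1$, with $f_j$ supported where $x \in \Omega_j$, such that the following holds. If
\begin{equation}\label{eq:Ft}
F_t(\lambda) = \chi(\lambda) e^{-itT\lambda}, \qquad \psi_{j,t} = e^{it\phi_j} f_j,
\end{equation}
then $|\langle F_t(d\Pi_t(P)) \psi_{0,t}, \psi_{1,t} \rangle| \geq 1/2$ for all sufficiently large $t$.
\end{prp}
\begin{proof}
Put $h = 1/t$ and $\PP_h = d\Pi_t(P)$. We construct an approximate solution of $(-ih\partial_\tau + \PP_h)\psi = 0$.

\emph{The operator.} The operator $P$ is a noncommutative polynomial in $X_0,\dots,X_n$ and in elements $Y$ of $\lie{g}_1 \cap \ker d\varpi$. We have $d\Pi_t(Y) = d\pi_y(Y)$ and $d\Pi_t(X_a) = d\pi_y(X_a) + hX_a$, where the last $X_a$ acts in the variable $x$. For a real smooth function $\phi$, write $X\phi = (X_0\phi,\dots,X_n\phi)$. Conjugation by $e^{i\phi/h}$ replaces $hX_a$ with $iX_a\phi + hX_a$. Therefore
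\begin{equation}\label{eq:conjugation}
e^{-i\phi/h} \PP_h e^{i\phi/h} = H(X\phi,y) + h \PP^{(1)} + \dots + h^\nu \PP^{(\nu)}.
\end{equation}
Here the $\PP^{(j)}$ are differential operators in $x$, independent of $h$, whose coefficients are smooth functions with values in the Weyl algebra. Moreover,
\[\PP^{(1)} = -i \sum_a (\partial_{\xi_a} H)(X\phi,y) \, X_a + \text{a term of order zero in $x$.}\]

\emph{The phase.} Let $J$ and $\gamma$ be given by Lemma~\ref{lem:trajectory}. Since the $[X_a,X_b]$ with $a<b$ are linearly independent, there is $\lambda_0 \in \lie{s}^*$ with
\[\lambda_0(X_a) = \xi^0_a, \qquad \lambda_0([X_b,X_a]) = J_{ab},\]
which vanishes on the layers of degree at least three. The Hamilton--Jacobi problem
\begin{equation}\label{eq:eikonal}
\partial_\tau \phi + E(X\phi,y) = 0, \qquad \phi(0,x,y) = \lambda_0(\log x),
\end{equation}
has a smooth solution in a neighbourhood of $(0,e,y^0)$. We take this neighbourhood so small that $(X\phi,y)$ stays in a ball contained in $\OO$, on which the lowest eigenspace has a smooth orthonormal frame $(\omega_\iota)_\iota$ with values in $\Sz(\R^r)$.

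Let $v_a = (\partial_{\xi_a}E)(X\phi,y)$ and $\mathcal{V} = \partial_\tau + \sum_a v_a X_a$. Differentiating \eqref{eq:eikonal} along $Y \in \lie{s}$ gives
\[\mathcal{V}(Y\phi) = \sum_b v_b \, [X_b,Y]\phi.\]
Consider the integral curve of $\mathcal{V}$ through $(0,e,y^0)$, at whose initial point $Y\phi = \lambda_0(Y)$. By downward induction on the degree, $Y\phi$ vanishes along this curve when $Y$ has degree at least three, and is constant when $Y$ has degree two. Hence $X\phi$ solves \eqref{eq:euler} along it, and the integral curve is $(\tau,\gamma(\tau),y^0)$. Fix $T>0$ so small that this curve stays in the domain of $\phi$ for $0 \leq \tau \leq T$, and that $\gamma(T) \in S^\circ$.

\emph{The amplitude.} From now on $H$, $E$, $\pr$ and $\omega_\iota$ are evaluated at $(X\phi,y)$. We look for $f = \sum_\iota c_\iota(\tau,x,y) \, \omega_\iota$ such that
\begin{equation}\label{eq:transport}
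\pr \, (-i\partial_\tau + \PP^{(1)}) f = 0.
\end{equation}
Differentiating the identity $(H-E)\pr = 0$ in $\xi_a$ gives $\pr (\partial_{\xi_a}H) \pr = v_a \pr$. So \eqref{eq:transport} takes the form $\mathcal{V} c = \Lambda c$, for a smooth matrix $\Lambda$. This is a linear ordinary differential equation along the integral curves of $\mathcal{V}$.

We solve it with initial data supported in a small neighbourhood of $(e,y^0)$, normalized so that $\|f(0)\| = 1$. If the neighbourhood is small enough, then the solution exists for $0 \leq \tau \leq T$, and is supported in a thin tube around $(\tau,\gamma(\tau),y^0)$. In particular, we can arrange that the projections $\Omega_0$, $\Omega_1$ on $S$ of the supports of $f(0)$, $f(T)$ satisfy $\Omega_0^{-1}\Omega_1 \subseteq S^\circ$. We can also arrange that
\begin{equation}\label{eq:energy}
|E - E^0| \leq E^0/8 \quad\text{on the support of $f(0)$,} \qquad\text{where } E^0 = E(\xi^0,y^0).
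\end{equation}

Now put
\[\tilde f = -(H-E)^{-1}(1-\pr)(-i\partial_\tau + \PP^{(1)}) f.\]
By Lemma~\ref{lem:band}, $\tilde f$ is a smooth $\Sz(\R^r)$-valued function, and it is supported in the same tube. By \eqref{eq:conjugation}, \eqref{eq:eikonal} and \eqref{eq:transport}, the function $\psi = e^{i\phi/h}(f + h\tilde f)$ satisfies
\[\|(-ih\partial_\tau + \PP_h) \psi(\tau)\| = O(h^2) \qquad\text{uniformly for $0 \leq \tau \leq T$.}\]
Duhamel's formula yields $\|e^{-iT\PP_h/h}\psi(0) - \psi(T)\| = O(h)$.

\emph{The spectral cut-off.} Let $f_0 = f(0)$ and $f_1 = f(T)$. Let $\phi_0,\phi_1$ be smooth functions which agree with $\phi(0),\phi(T)$ near the supports of $f_0,f_1$. With the notation \eqref{eq:Ft}, we have shown that
\[\|e^{-itT\PP_h}\psi_{0,t} - \psi_{1,t}\| = O(h).\]
Choose $0 \leq \chi \leq 1$ with $\chi = 1$ on $[E^0/2,3E^0/2]$, so that $|1-\chi(\lambda)| \leq 2|\lambda-E^0|/E^0$. By \eqref{eq:conjugation} and \eqref{eq:energy},
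\[\|(1-\chi(\PP_h))\psi_{0,t}\| \leq \frac{2}{E^0} \|(\PP_h - E^0)\psi_{0,t}\| \leq \frac14 + O(h).\]
Since $\|\psi_{0,t}\| = 1$, we conclude that $|\langle F_t(\PP_h)\psi_{0,t},\psi_{1,t}\rangle| \geq 3/4 - O(h)$.
\end{proof}

\section{Lower bounds for the thresholds}\label{section:lower}

We can now combine the two halves of the argument. As before, $G$ is one of the groups of \S\ref{section:groups}, and $\kappa$ is given by \eqref{eq:kappa}.

\begin{prp}\label{prp:L1}
Let $P$ be a positive Rockland operator on $G$, and let $F_t$ be as in Proposition~\ref{prp:packets}. There is $c>0$ such that $\|\Kern_P F_t\|_1 \geq c t^\kappa$ for all sufficiently large $t$.
\end{prp}
\begin{proof}
By (R1) and Proposition~\ref{prp:packets},
\[\frac12 \leq \|\Kern_P F_t\|_1 \, \sup_{g \in G} |\langle \Pi_t(g)\psi_{1,t},\psi_{0,t}\rangle|.\]
The inner product on the right equals
\[\int_{\Omega_0} \int \big\langle \pi_y(g) \, \psi_{1,t}(x\,\delta_{1/t}(\varpi(g)),y), \, \psi_{0,t}(x,y) \big\rangle \,dy\,dx.\]
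It vanishes unless $\varpi(g) \in \delta_t(\Omega_0^{-1}\Omega_1)$, and $\Omega_0^{-1}\Omega_1$ is a compact subset of $S^\circ$. The functions $\psi_{j,t}(x,\cdot)$ satisfy \eqref{eq:symbol} uniformly in $x$ and $t$. By Proposition~\ref{prp:decay}, the inner product is $O(t^{-\kappa})$, uniformly in $g$.
\end{proof}

\begin{prp}\label{prp:Lp}
Every homogeneous weighted subcoercive system $L$ on $G$ satisfies
\[\varsigma(L) \geq \kappa, \qquad \varsigma_p(L) \geq \kappa - \frac{Q}{2} + Q\left|\frac1p - \frac12\right| \quad (1 \leq p \leq \infty).\]
\end{prp}
\begin{proof}
The degrees $\nu_j$ of the $L_j$ are positive integers. Let $\mu$ be a common multiple of them, and let $q(\lambda) = \sum_j \lambda_j^{2\mu/\nu_j}$. Then $P = q(L)$ is a positive Rockland operator. Let $F_t$ be as in Proposition~\ref{prp:packets}, and put $m_t = F_t \circ q$, so that $m_t(L) = F_t(P)$. The $m_t$ are supported in a fixed compact subset of $\R^\ell \setminus \{0\}$, and
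\begin{equation}\label{eq:norms}
\|m_t\|_{B^s_{\infty,\infty}} + \|F_t\|_{B^s_{\infty,\infty}} \leq C_s t^s \qquad (s>0, \ t \geq 1).
\end{equation}

By duality, we may assume that $1 \leq p \leq 2$. Write $K_t = \Kern_P F_t$. If $\tilde\chi \in \D(\R)$ equals one on the support of $\chi$, then $K_t = F_t(P) \Kern_P\tilde\chi$. Since $\Kern_P\tilde\chi \in L^1 \cap L^2$, it follows that
\[\|K_t\|_p \leq C \|m_t(L)\|_{p \to p}.\]
Let $\varepsilon>0$. By (R4) and \eqref{eq:norms},
\[\int_{\langle g \rangle > t^{1+\varepsilon}} |K_t(g)| \,dg \leq C_\alpha t^{Q/2+1-\varepsilon\alpha},\]
which tends to zero if $\alpha$ is large. On the complementary set we apply H\"older's inequality. Proposition~\ref{prp:L1} then gives, for large $t$,
\[t^\kappa \leq C t^{(1+\varepsilon)Q(1-1/p)} \|m_t(L)\|_{p \to p}.\]
Since $\varepsilon$ is arbitrary, \eqref{eq:norms} shows that $\varsigma_p(L) \geq \kappa - Q(1-1/p)$. This is the second claim, and the first follows by letting $p \to 1$.
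\end{proof}

It remains to choose the parameters.

\begin{theo}\label{thm:main}
For every $k \geq 2$ there is a constant $C_k$ with the following property. For every integer $d \geq C_k$, there is a stratified group of step $k$ and topological dimension $d$ on which every homogeneous weighted subcoercive system $L$, and in particular every homogeneous sublaplacian, satisfies
\[\frac{kd}{2} - C_k d^{2/3} \leq \varsigma(L) \leq \frac{Q}{2} \leq \frac{kd}{2}\]
and, for $1 \leq p \leq \infty$,
\[kd\left|\frac1p-\frac12\right| - C_k d^{2/3} \leq \varsigma_p(L) \leq Q\left|\frac1p-\frac12\right|.\]
\end{theo}
\begin{proof}
The upper bounds are \eqref{eq:upper}. For the lower bounds, take $n = \lfloor d^{1/3} \rfloor$. If $d$ is large, then $n \geq k$, and $\dim\lie{s} \leq C_k d^{2/3}$ by \eqref{eq:dimS}. Let $N \geq 1$ and $N_0$ be the quotient and the remainder of the division of $d - \dim\lie{s}$ by $2n+2k-1$. By \eqref{eq:dimG}, the resulting group has dimension $d$. Since $N \leq d^{2/3}$ and $N_0 < 2n+2k$,
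\[2\kappa = k(d - \dim\lie{s} - N_0) - k(4k-3)N \geq kd - C_k d^{2/3},\]
after enlarging $C_k$. Now apply Proposition~\ref{prp:Lp}, and use that $Q \leq kd$ and $|1/p-1/2| \leq 1/2$.
\end{proof}

Some error term of power size is unavoidable in the comparison with $kd/2$. Indeed, every group of step $k$ has $d \leq k(\dim\lie{g}_1)^k$, and so $Q \leq kd - (d/k)^{1/k}$.

The second case in \eqref{eq:kappa} gives groups whose step is proportional to their dimension.

\begin{theo}\label{thm:quadratic}
For every $k \geq 2$ there is a stratified group with three generators, of step $k$, topological dimension $2k$ and homogeneous dimension $k^2+1$, on which every homogeneous weighted subcoercive system satisfies
\[\varsigma(L) \geq \lfloor (k-1)^2/4 \rfloor.\]
Moreover, the supremum of $\varsigma(L)$ over all homogeneous sublaplacians on stratified groups of dimension $d$ lies between $d^2/16 - O(d)$ and $d(d+1)/4$.
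\end{theo}
\begin{proof}
Take $n=0$, $N=1$ and $N_0=0$ in Proposition~\ref{prp:Lp}. The group is generated by $X_0,A_1,B_1$, and $Q = 1 + k(k-1) + k$. Taking $N_0 = 1$ gives the same lower bound in dimension $2k+1$. The upper bound follows from \eqref{eq:upper}, because $Q \leq d(d+1)/2$ on every stratified group.
\end{proof}

\section{Applications}\label{section:applications}

In this section $G$ is the group of step $k$ and dimension $d$ given by Theorem~\ref{thm:main}.

\subsection{Waves, imaginary powers and Bochner--Riesz means}
On groups of Heisenberg type, the loss of derivatives in $L^p$ estimates for the wave equation is $(d-1)|1/p-1/2|$, as it is on $\R^d$ \cite{MSe}. For a general sublaplacian, the loss is at least this much \cite{MMN}. On $G$ it is asymptotically $k$ times as large.

\begin{cor}\label{cor:wave}
Let $L$ be a homogeneous sublaplacian on $G$, let $1 \leq p \leq \infty$, and let $s \geq 0$. Suppose that one of the following holds:
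\begin{itemize}
\item[(i)] $(1+L)^{-s/2}\cos\sqrt{L}$ is bounded on $L^p(G)$;
\item[(ii)] $\|L^{i\tau}\|_{p \to p} \leq C(1+|\tau|)^s$ for all $\tau \in \R$;
\item[(iii)] $(1-L)_+^s$ is bounded on $L^p(G)$.
\end{itemize}
Then $s \geq kd\,|1/p-1/2| - C_k d^{2/3} - 2$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}, it is enough to show that $\varsigma_p(L) \leq s+2$. Let $F$ be smooth and supported in a fixed compact subset of $\left]0,\infty\right[$, and let $\chi \in \D(\left]0,\infty\right[)$ equal one on that set.

In case (i), the operators $(1+\tau^2L)^{-s/2}\cos(\tau\sqrt{L})$ are uniformly bounded, by homogeneity. By (R4), $\chi(L)(1+\tau^2L)^{s/2}$ has norm $O((1+|\tau|)^s)$. Hence so has $\chi(L)\cos(\tau\sqrt{L})$. Fourier inversion for the even function $F(\lambda^2)$ gives $\|F(L)\|_{p \to p} \leq C\|F\|_{B^{s+1}_{\infty,\infty}}$. In case (ii), the same bound follows from Fourier inversion for $F(e^\lambda)$.

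In case (iii), let $j = \lceil s \rceil$. The function $(1-\lambda)_+^j$ is an integrable superposition of dilates of $(1-\lambda)_+^s$. So the operators $(1-L/R)_+^j$ are uniformly bounded for $R>0$. The formula
\[F(L) = \frac{(-1)^{j+1}}{j!} \int_0^\infty F^{(j+1)}(R) \, R^j \, (1-L/R)_+^j \,dR\]
then gives $\varsigma_p(L) \leq j+1 \leq s+2$.
\end{proof}

\subsection{Non-homogeneous sublaplacians}
The multiplier theorem of Alexopoulos \cite{Al}, on groups of polynomial growth, requires an order of smoothness greater than half of both the local dimension and the dimension at infinity. The latter is asymptotically necessary even for elliptic operators, whose local dimension is $d$.

\begin{cor}
Let $Y_1,\dots,Y_j$ generate $\lie{g}$, and let $\Delta = -\sum_i Y_i^2$; for example, $\Delta$ may be the Laplace--Beltrami operator of any left-invariant metric on $G$. If the estimate \eqref{eq:MH} of order $s$ holds for $\Delta$ and for some $p \in \left]1,\infty\right[$, then $s \geq kd\,|1/p-1/2| - C_k d^{2/3}$.
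\end{cor}
\begin{proof}
The components $Y_i'$ of the $Y_i$ in $\lie{g}_1$ span $\lie{g}_1$, so $L = -\sum_i (Y_i')^2$ is a homogeneous sublaplacian. The operator $\Delta_\varepsilon = -\sum_i (\varepsilon^{-1}\delta_\varepsilon Y_i)^2$ is conjugate to $\varepsilon^{-2}\Delta$ by a dilation. As $\varepsilon \to 0$, it converges to $L$ on $\D(G)$, which is a common core, and hence in the strong resolvent sense. Therefore, for $F$ smooth and supported in a fixed compact subset of $\left]0,\infty\right[$,
\[\|F(L)\|_{p \to p} \leq \liminf_{\varepsilon \to 0} \|F(\varepsilon^{-2}\Delta)\|_{p \to p} \leq C\|F\|_{B^s_{\infty,\infty}}.\]
Thus $s \geq \varsigma_p(L)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
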